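\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{T}{Theorem}[section]
\newtheorem{Corollary}[T]{Corollary}
\newtheorem{Proposition}[T]{Proposition}
\newtheorem{Lemma}[T]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[T]{Definition}
\newtheorem{Example}[T]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ck}{\mathcal K}
\newcommand{\cm}{\mathcal M}
\newcommand{\cp}{\mathcal P}
\newcommand{\cq}{\mathcal Q}
\newcommand{\cv}{\mathcal V}
\newcommand{\cz}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\operatorname{Diff}}
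\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\title{Equilibrium States of Typical Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that almost every $C^\infty$ map of a closed manifold, if its topological entropy is positive, has finitely many ergodic measures of maximal entropy, and that each of them mixes exponentially fast up to a period. The dimension is arbitrary. The map may be a diffeomorphism or have critical points, and no expansion, hyperbolicity or domination is assumed.

The same holds, simultaneously, for all smooth potentials that have no equilibrium state of zero entropy, and in this range phase transitions are isolated. In place of a Markov structure we use a finite matrix, obtained by discretizing the action of the map on volume elements, whose determinant detects the pressure.
\end{abstract}

\tableofcontents

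\section{Introduction}

This paper describes the equilibrium states of a typical smooth map. We show that, unless one of them has zero entropy, only finitely many are ergodic, and these have exponential decay of correlations up to a period.

For uniformly hyperbolic or expanding systems such conclusions come from finite Markov partitions \cite{Bo}. For a general $C^\infty$ map, Newhouse \cite{N2} deduced from Yomdin's theory \cite{Yo} that every continuous potential has an equilibrium state. The known results on the number of these states, and on their mixing, rest on some form of hyperbolicity. In low dimension positive entropy provides it. Finiteness of the set of ergodic measures of maximal entropy is due to Hofbauer \cite{Ho} and Buzzi \cite{Bu} on the interval, and to Buzzi, Crovisier and Sarig \cite{BCS1} for surface diffeomorphisms. For exponential mixing on surfaces see \cite{BCS2,LY}.

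For non-invertible maps in any dimension, Pinheiro \cite{Pi} built induced Markov maps to which the expanding measures lift, and proposed them as a step towards a thermodynamic formalism for general non-uniformly hyperbolic systems. This led to the theorem of Pinheiro and Varandas \cite{PV} on uniqueness among the expanding measures of a strongly transitive map. See \cite{VV,LOP,Li} for other non-invertible systems, and \cite{RHTU} for partially hyperbolic diffeomorphisms with compact center leaves. The most general results that we know of assume a gap in the entropy. Burguet, Liao and Tong \cite{BLT} treat diffeomorphisms whose entropy exceeds the second largest exterior growth rate, and Delplanque and Li \cite{DL} treat strongly entropy expanding maps.

A statement about \emph{every} map needs some such assumption: the product of an Anosov map with the identity of the circle has uncountably many ergodic measures of maximal entropy. We remove the assumption at the cost of a null set of maps.

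The idea is the following. The pressure is the growth rate of the weighted volume elements carried by the map. Discretize this action on a fine finite partition. The discretization error oscillates on a very small scale, so a small random perturbation of the map averages it out whenever the orbit passes through a place that it visits only once. Orbits that seldom do this consist largely of repetitions, and so they lose pressure. Hence repeated errors are negligible, and the pressure is read from a finite matrix. Lyapunov exponents play no role in this mechanism, so zero exponents and critical points cause no difficulty.

\subsection{Statement of main results}

Let $M$ be a compact Riemannian manifold without boundary, of dimension $d\ge1$.

\subsubsection{Typical maps}

In Section~\ref{SecRandom} we construct a compactly supported probability $\PP$ on $\Diff^\infty(M)$. It is the law of a composition of independent local perturbations at all scales. It can be placed in any prescribed neighborhood of the identity and, if $d\ge2$, on the volume preserving diffeomorphisms.

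\begin{Definition}
A property holds for \emph{almost every map} if, for every $f\in C^\infty(M,M)$, it holds for $h\circ f$ for $\PP$-almost every $h$.
\end{Definition}

This is a form of prevalence \cite{HK}. Such a property is $C^\infty$ dense among all maps, among diffeomorphisms and, if $d\ge2$, among volume preserving maps.

\begin{Definition}
A $g$-invariant probability $\nu$ is \emph{exponentially mixing} if for each $\alpha\in(0,1]$ there are $C>0$ and $\vartheta<1$ such that
$$\Big|\int u\cdot v\circ g^n\,d\nu-\int u\,d\nu\int v\,d\nu\Big|\le C\vartheta^n\|u\|_{C^\alpha}\|v\|_{C^\alpha}$$
for all $\alpha$-H\"older $u,v$ and all $n\ge0$. A probability $\mu$ is \emph{exponentially mixing up to a period} if $\mu=\frac1p\sum_{i=0}^{p-1}g^i_*\nu$ for some $p\ge1$ and some $\nu$ that is invariant and exponentially mixing for $g^p$.
\end{Definition}

\begin{maintheorem}[Measures of maximal entropy]\label{ThmA}
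For almost every $C^\infty$ map $g:M\to M$ the following holds. If $\htop(g)>0$, then $g$ has finitely many ergodic measures of maximal entropy, and each of them is exponentially mixing up to a period.
\end{maintheorem}

\subsubsection{Equilibrium states}

For a continuous $\phi:M\to\RR$ put
$$P(g,\phi)=\sup_\mu\Big(h_\mu(g)+\int\phi\,d\mu\Big),\qquad\beta(g,\phi)=\max_\mu\int\phi\,d\mu,$$
where $\mu$ runs over the $g$-invariant probabilities. An \emph{equilibrium state} is a measure attaining the pressure $P(g,\phi)$. As in \cite{IR}, we call $\phi$ \emph{hyperbolic} for $g$ if $P(g,\phi)>\beta(g,\phi)$. This says exactly that no equilibrium state has zero entropy. Despite the name, it does not involve the derivative of $g$.

\begin{maintheorem}[Equilibrium states]\label{ThmB}
Fix a continuous $\phi_0:M\to\RR$. For almost every $C^\infty$ map $g:M\to M$, every hyperbolic potential $\phi\in\phi_0+C^\infty(M)$ has finitely many ergodic equilibrium states, and each of them is exponentially mixing up to a period.
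\end{maintheorem}

With $\phi_0=0$, one null set of maps serves for all smooth potentials. A potential that is merely continuous is also allowed, but then the null set depends on it.

\begin{maintheorem}[Phase transitions are isolated]\label{ThmC}
For $g$ and $\phi$ as in Theorem~\ref{ThmB} and every $\xi\in C^\infty(M)$, there is $t_0>0$ such that $t\mapsto P(g,\phi+t\xi)$ is real analytic on $0<|t|<t_0$.
\end{maintheorem}

The three theorems follow from Theorem~\ref{ThmD}, which provides the finite matrix.

\subsection{Overview of the paper}

Section~\ref{SecVolume} recalls how volume growth and pressure are related. In Section~\ref{SecModels} we define \emph{finite models} and show that they imply finiteness and exponential mixing. Both sections concern a single map.

The measure $\PP$ is defined in Section~\ref{SecRandom}. In Section~\ref{SecRepetitions} we bound the weight of the orbits that repeat themselves. Section~\ref{SecConstruction} constructs a finite model for almost every map and proves the main theorems. Section~\ref{SecExamples} contains examples.

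Several ingredients are borrowed. Gou\"ezel and Liverani \cite{GL} studied equilibrium states of hyperbolic sets through operators on a Grassmann bundle. Our discretization is Ulam's \cite{Ul}, and it is combined with an operator renewal equation as in \cite{Sa}. Tsujii \cite{Ts} used random local perturbations to obtain physical measures for typical partially hyperbolic endomorphisms. Counting orbits by pointers to earlier blocks comes from data compression \cite{OW}, and the induction on scales is in the spirit of \cite{FS}.

\section{Volume growth and pressure}\label{SecVolume}

Let $\bE$ be the disjoint union, over $0\le k\le d$, of the bundles of $k$-dimensional subspaces of $TM$. We write its points as $\bx=(x,E)$, and we regard functions on $M$ as functions on $\bE$. Fix a Riemannian metric on $\bE$, with volume $\fm$. For a smooth $F:M\to M$ put
$$JF(\bx)=\big|\det DF(x)|_E\big|,\qquad\hat F(\bx)=(F(x),DF(x)E),$$
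with $JF=1$ when $k=0$. Where $JF(\bx)=0$, replace $DF(x)E$ by a measurably chosen $k$-plane at $F(x)$. This choice never matters, because $\hat F$ always comes with the factor $JF$.

\begin{Lemma}[Yomdin]\label{LemYomdin}
Let $\mathcal F\subset C^\infty(M,M)$ be compact and $\eps>0$. For every large $T$ there are $\eta,C>0$ with the following property. If each of $F_1,\dots,F_n$ is a composition of $T$ elements of $\mathcal F$, and $c_0,\dots,c_n\in M$, then
$$\int_Y J(F_n\circ\dots\circ F_1)\,d\fm\le Ce^{\eps Tn},$$
where $Y$ is the set of $\bx$ with $\dist(F_j\circ\dots\circ F_1(x),c_j)\le\eta$ for $0\le j\le n$.
\end{Lemma}

\begin{proof}
Say that a map is $L$-bounded if its derivatives of orders $1,\dots,r$ have norm at most $L$. Let $B_t$ be the closed ball of radius $t$ in $\RR^d$. We use the reparametrization lemma of Yomdin and Gromov \cite{Yo,Gr}:

\emph{If $\sigma:[0,1]^k\to B_2$ is $1$-bounded and $G:B_3\to\RR^d$ is $L$-bounded, $L\ge1$, then $(G\circ\sigma)^{-1}(B_1)$ is covered by the images of at most $C(r,d)L^{d/r}$ maps $\tau:[0,1]^k\to[0,1]^k$ of class $C^r$ such that $G\circ\sigma\circ\tau$ is $1$-bounded with values in $B_2$.}

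Let $\Lambda\ge2$ be a Lipschitz constant for $\mathcal F$. Choose $r$ with $d\log\Lambda<\eps r$. For large $T$ we have $C(r,d)(2\Lambda^T)^{d/r}\le e^{\eps T}$. Suppose $Y\ne\emptyset$, and use exponential charts at the points $c_j$, dilated by $1/\eta$. If $\eta$ is small, every $F_j$ is $2\Lambda^T$-bounded on $B_3$ in these charts.

Consider an affine $k$-plane in the first chart. Applying the reparametrization lemma $n$ times, we cover its part inside the tube by $Ce^{\eps Tn}$ pieces whose final images have bounded volume, counted with multiplicity. Now integrate over the translates of the plane and over its direction.
\end{proof}

Write $S_n\Phi=\sum_{i<n}\Phi\circ F^i$ and
$$Z_n(\Phi)=\int_{\bE}e^{S_n\Phi}\,JF^n\,d\fm.$$

\begin{Proposition}[Kozlovski's formula \cite{Ko}]\label{PropKozlovski}
If $F$ is $C^\infty$ and $\Phi$ is continuous, then $\frac1n\log Z_n(\Phi)\to P(F,\Phi)$.
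\end{Proposition}

For completeness, the Appendix contains a proof that allows critical points.

The entropy of a $C^\infty$ map is an upper semicontinuous function of the measure \cite{N2}. So equilibrium states exist, and a limit of equilibrium states of potentials $\Phi_j\to\Phi$ is an equilibrium state of $\Phi$. It follows that, for continuous $\Theta$,
\begin{equation}\label{EqDerivative}
\lim_{t\downarrow0}\frac{P(F,\Phi+t\Theta)-P(F,\Phi)}t=\max\Big\{\int\Theta\,d\nu\,;\ \nu\text{ an equilibrium state of }\Phi\Big\}.
\end{equation}

\section{Finite models}\label{SecModels}

Fix a $C^\infty$ map $F$ and a continuous potential $\Phi$. For $\psi:M\to\CC$ define
$$\ck_\psi u=e^{\Phi+\psi}\,JF\cdot u\circ\hat F.$$
Given a finite Borel partition of $\bE$ into cells of positive measure, let $\Pi u$ be the function equal on each cell to the $\fm$-average of $u$ over that cell. Put $Q=1-\Pi$. These operators act on bounded Borel functions defined everywhere. An operator of the form $\Pi\cdots\Pi$ is regarded as a matrix on the range of $\Pi$, and $\|\cdot\|$ is its norm in $L^2(\fm)$.

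\begin{Definition}[Finite model]\label{DefModel}
The partition is a \emph{finite model} for $(F,\Phi)$ if there are $r\in\mathbb N$, $C,\delta>0$ and $0<\kappa<e^{P(F,\Phi)}$ such that
\begin{equation}\label{EqModel}
\big\|\Pi\,\ck_{\psi_1}Q\,\ck_{\psi_2}Q\cdots Q\,\ck_{\psi_n}\Pi\big\|\le C\kappa^n
\end{equation}
for all $n\ge1$ and all complex $\psi_1,\dots,\psi_n$ with $\|\psi_j\|_{C^r}\le\delta$.
\end{Definition}

In the rest of this section $(F,\Phi)$ has a finite model. Subtracting a constant from $\Phi$, we assume that $P(F,\Phi)=0$, so that $\kappa<1$. We abbreviate $P(F,\Phi+\psi)$ to $P(\psi)$. Define
$$\cm(z,\psi)=\sum_{n\ge1}z^n\,\Pi\ck_\psi(Q\ck_\psi)^{n-1}\Pi,\qquad D(z,\psi)=\det\big(1-\cm(z,\psi)\big).$$
Both are holomorphic for $|z|<1/\kappa$ and $\|\psi\|_{C^r}<\delta$, with $\psi$ in any finite dimensional space. Also $D(0,\psi)=1$. Inserting $1=\Pi+Q$ between consecutive factors of $\ck_\psi^n$ gives, for small $z$, the renewal equation
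\begin{equation}\label{EqRenewal}
\sum_{n\ge0}z^n\,\Pi\ck_\psi^n\Pi=\big(1-\cm(z,\psi)\big)^{-1}.
\end{equation}

\begin{Lemma}\label{LemDeterminant}
Let $\cz(z,\psi)=\sum_{n\ge0}z^nZ_n(\Phi+\psi)$.
\begin{enumerate}
\item The product $D\cz$ extends holomorphically to $|z|<1/\kappa$.
\item For small real $\psi$, the point $e^{-P(\psi)}$ is a pole of $\cz(\cdot,\psi)$ and a zero of $D(\cdot,\psi)$.
\item For real $\xi\in C^\infty(M)$ there is $j\ge1$ such that, for small $\sigma\ge0$, the function $P(\sigma^j\xi)$ is given by a convergent power series in $\sigma$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $Z_n(\Phi+\psi)=\int\Pi\ck^n_\psi\Pi1\,d\fm$. So (1) follows from \eqref{EqRenewal} and Cramer's rule.

For real $\psi$ the series $\cz$ has positive coefficients. By Proposition~\ref{PropKozlovski} its radius of convergence is $e^{-P(\psi)}$, which is less than $1/\kappa$ when $\psi$ is small. By Pringsheim's theorem this point is a singularity. This proves (2).

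Near $(z,s)=(1,0)$, the zero set of $D(z,s\xi)$ consists of finitely many Puiseux branches. Distinct branches take distinct values for small $s>0$. Thus the continuous root $e^{-P(s\xi)}$ follows one of them, which gives (3).
\end{proof}

\begin{T}[Finiteness]\label{ThmFinite}
The number of ergodic equilibrium states of $(F,\Phi)$ is at most the order $N$ of the zero of $D(\cdot,0)$ at $z=1$.
\end{T}

\begin{proof}
Suppose that $\mu_0,\dots,\mu_N$ are distinct ergodic equilibrium states. They are mutually singular. So, given $\eps>0$, there is a smooth partition of unity $\chi_0,\dots,\chi_N$ with $\int\chi_i\,d\mu_i>1-\eps$. Put
$$u=-\sum_i\tfrac{i^2}2\chi_i,\qquad v=\sum_ii\chi_i,\qquad p(\tau)=\max_{0\le i\le N}\big(i\tau-\tfrac{i^2}2\big).$$
Let $p_\eps(\tau)$ be the right derivative at $s=0$ of the convex function $s\mapsto P(su+s\tau v)$. Then
$$\max_i\int(u+\tau v)\,d\mu_i\le p_\eps(\tau)\le\max_M(u+\tau v)\le p(\tau).$$
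Hence $p_\eps(\tau)\to p(\tau)$ as $\eps\to0$.

Let $H_\eps(\zeta,s,s')$ be the lowest nonzero homogeneous part of the Taylor series of $D(e^{-\zeta},su+s'v)$ at the origin. Setting $s=s'=0$ shows that its degree is at most $N$. Substitute $s'=s\tau$ and $\zeta=P(su+s\tau v)$, use Lemma~\ref{LemDeterminant}(2), and let $s\downarrow0$. We obtain $H_\eps(p_\eps(\tau),1,\tau)=0$ for every $\tau\in\RR$.

The polynomials $H_\eps(\zeta,1,\tau)$ are nonzero. Normalize their coefficients and take a limit point as $\eps\to0$. It is a nonzero polynomial of degree at most $N$ that vanishes on the graph of $p$. But this graph contains segments of $N+1$ distinct lines, a contradiction.
\end{proof}

\begin{T}[Mixing]\label{ThmMixing}
Let $\mu$ be an ergodic equilibrium state of $(F,\Phi)$. The operator $v\mapsto v\circ F$ has finitely many eigenvalues on $L^2(\mu)$. If $1$ is the only one, then $\mu$ is exponentially mixing.
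\end{T}

\begin{proof}
Let $u,v$ be real functions in the unit ball of $C^r$, and put $C_m=\int u\cdot v\circ F^m\,d\mu$. Constants below do not depend on $u,v$. Fix $R>1$ with $R^2\kappa<1$. We will show that
\begin{equation}\label{EqContinuation}
D(w,0)\sum_{m\ge1}C_mw^m\ \text{ extends holomorphically to }|w|<R,\text{ with a uniform bound.}
\end{equation}

\emph{Step 1: approximating $\mu$.} By Theorem~\ref{ThmFinite} there is a smooth $\xi$ whose integral for $\mu$ is larger than for every other ergodic equilibrium state. If $s>0$ and $\nu$ is an equilibrium state of $\Phi+s\xi$, then $\int\xi\,d\nu\ge\int\xi\,d\mu$. Therefore these states converge to $\mu$ as $s\downarrow0$.

Take $j$ from Lemma~\ref{LemDeterminant}(3). For small $\zeta,\sigma>0$ put
$$s=\sigma^j,\qquad z=e^{-P(s\xi)-\zeta},\qquad\fm_n=e^{S_n(\Phi+s\xi)}JF^n\,\fm.$$
Both $s$ and $z$ extend holomorphically in $(\zeta,\sigma)$ near the origin. Define
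$$b=\sum_nnz^n\fm_n(\bE),\qquad c_m=\frac1b\sum_nz^n\sum_{0\le i<n-m}\int u\circ F^i\cdot v\circ F^{i+m}\,d\fm_n.$$
Then $|c_m|\le1$. We claim that
\begin{equation}\label{EqIterated}
\lim_{\sigma\downarrow0}\limsup_{\zeta\downarrow0}|c_m-C_m|=0.
\end{equation}
Let $\Theta=\pm u\cdot v\circ F^m$. By Jensen's inequality and Proposition~\ref{PropKozlovski}, for every $t>0$,
$$\limsup_n\frac{\int S_n\Theta\,d\fm_n}{n\,\fm_n(\bE)}\le\frac{P(s\xi+t\Theta)-P(s\xi)}t.$$
By \eqref{EqDerivative}, the left side is at most the maximum of $\int\Theta\,d\nu$ over the equilibrium states $\nu$ of $\Phi+s\xi$. This maximum tends to $\int\Theta\,d\mu$ as $s\downarrow0$. Also $b\to\infty$ as $\zeta\downarrow0$, by Lemma~\ref{LemDeterminant}(2), so any finite set of values of $n$ is negligible in $c_m$. This proves \eqref{EqIterated}.

\emph{Step 2: continuing the approximations.} Consider the operator $\widetilde\ck=\mathbf A\,\ck_{s\xi}$ on $\CC^3$-valued functions, where
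$$\mathbf A(x)=\begin{pmatrix}1&u(x)&0\\0&w&wv(x)\\0&0&1\end{pmatrix}.$$
The $(1,3)$ entry of $\mathbf A(x_0)\cdots\mathbf A(x_{n-1})$ is $\sum_{i<i'}u(x_i)w^{i'-i}v(x_{i'})$. Hence $b\sum_{m\ge1}c_mw^m$ is a matrix coefficient of $\sum_nz^n\Pi\widetilde\ck^n\Pi$. As in \eqref{EqRenewal}, this sum is $(1-\widetilde\cm)^{-1}$, where $\widetilde\cm$ is formed from $\widetilde\ck$ as $\cm$ was formed from $\ck_\psi$.

The matrix $\widetilde\cm$ is block triangular, with diagonal blocks $\cm(z,s\xi)$, $\cm(zw,s\xi)$, $\cm(z,s\xi)$. In an off-diagonal block, the coefficient of $z^n$ is a sum of at most $n^2$ terms. Each is a power $w^i$, $i\le n$, times a product as in \eqref{EqModel} with $u$ or $v$ inserted in one or two distinct places. Since $u\ck_\psi=\partial_t\ck_{\psi+tu}|_{t=0}$, Cauchy's estimate and \eqref{EqModel} bound these products by $C\kappa^n$. So $\widetilde\cm$ is holomorphic and bounded for $|z|,|w|<R$ and small $s$.

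Its determinant satisfies $\det(1-\widetilde\cm)=D(z,s\xi)^2D(zw,s\xi)$. Also $b=z\,\partial_z\cz(z,s\xi)$. By Cramer's rule and Lemma~\ref{LemDeterminant}(1),
\begin{equation}\label{EqQuotient}
D(zw,s\xi)\sum_{m\ge1}c_mw^m=\frac{A(\zeta,\sigma,w)}{B(\zeta,\sigma)}\qquad(|w|<1),
\end{equation}
where $B=D(z,s\xi)^2\,b$. Here $A$ and $B$ are holomorphic and bounded for $(\zeta,\sigma)$ near the origin and $|w|<R$. The function $B$ does not depend on $u,v$ and is not identically zero.

\emph{Step 3: passing to the limit.} Among the monomials $\zeta^i\sigma^k$ occurring in $B$, choose the one with least $i$ and then least $k$. Let $B_*\ne0$ be its coefficient, and let $A_*(w)$ be its coefficient in $A$.

For $|w|\le1/2$ the quotient \eqref{EqQuotient} is bounded as $\zeta,\sigma\downarrow0$. Letting $\zeta\downarrow0$ shows that $A$ is divisible by $\zeta^i$. Letting then $\sigma\downarrow0$ shows that the coefficient of $\zeta^i$ in $A$ is divisible by $\sigma^k$. So the iterated limit of $A/B$ is $A_*(w)/B_*$. This function is holomorphic and uniformly bounded on $|w|<R$. By \eqref{EqIterated} and dominated convergence, it equals $D(w,0)\sum C_mw^m$ for $|w|\le1/2$. This proves \eqref{EqContinuation}.

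\emph{Step 4: conclusion.} Choose $R'\in(1,R)$ such that $D(\cdot,0)$ has no zeros in $1<|w|\le R'$. The sequence $C_m$ is bounded. So, in $|w|\le R'$, the function $\sum C_mw^m$ has only simple poles, and they are zeros of $D(\cdot,0)$ on the unit circle. For $|\lambda|=1$ the mean ergodic theorem gives
$$\lim_{t\uparrow1}(1-t)\sum_{m\ge1}C_m(t/\lambda)^m=\int u\cdot\mathsf P_\lambda v\,d\mu,$$
where $\mathsf P_\lambda$ is the orthogonal projection onto the $\lambda$-eigenspace. Smooth functions are dense in $L^2(\mu)$. Hence every eigenvalue $\lambda$ satisfies $D(1/\lambda,0)=0$, and there are finitely many.

If $1$ is the only eigenvalue, then $w=1$ is the only possible pole. Cauchy's formula on $|w|=R'$ gives $|C_m-\int u\,d\mu\int v\,d\mu|\le C(R')^{-m}$. To treat H\"older observables, mollify them at scale $(R')^{-m/(4r)}$.
\end{proof}

\section{Random perturbations}\label{SecRandom}

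At level $l$ we use three scales,
$$\rho_l=2^{-l},\qquad a_l=2^{-l^2},\qquad s_l=2^{-l^3}.$$
They are the radius of a local perturbation, its amplitude, and the mesh of a partition.

\subsection{The measure $\PP$}

A vector field on $M$ induces one on $\bE$, and every tangent vector to $\bE$ arises in this way. By compactness there is a linear family $(X_\theta)_{\theta\in\RR^q}$ of smooth vector fields whose lifts span every tangent space of $\bE$. Let $\Psi_\theta$ be the time-one map of $X_\theta$. Then $\theta\mapsto\hat\Psi_\theta(\bx)$ is a submersion near $\theta=0$, uniformly in $\bx$.

Fix a large $l_1$. For $l\ge l_1$ let $\mathcal C_l$ be a maximal $\rho_l$-separated subset of $M$, so that $\#\mathcal C_l\le C2^{dl}$. For $c\in\mathcal C_l$ use a cutoff to obtain fields $X_{c,\theta}$, linear in $\theta$, which equal $X_\theta$ on $B(c,4\rho_l)$, vanish outside $B(c,5\rho_l)$, and satisfy
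$$\|X_{c,\theta}\|_{C^r}\le C_r|\theta|\rho_l^{-r-1}\qquad\text{for all }r.$$
If $d\ge2$, all these fields can be taken divergence free. Indeed, $SL(d,\RR)$ acts transitively on $k$-planes, and one can cut off a local primitive of the closed form $\iota_{X_\theta}\mathrm{vol}$.

Let $\Omega$ be the product of closed unit balls of $\RR^q$, one for each $l\ge l_1$ and $c\in\mathcal C_l$. Give its coordinates $\omega_c$ independent laws with the same smooth density, supported in the unit ball. The \emph{factor} of $c\in\mathcal C_l$ is the time-one map of $X_{c,a_l\omega_c}$. Order the factors by increasing level, and let $h_\omega$ be their composition, the lower levels acting first.

For each $r$, the $C^r$ norms of the fields are summable, uniformly in $\omega$. So the composition converges, and $\omega\mapsto h_\omega$ is continuous from $\Omega$ to $\Diff^\infty(M)$. Its image is as close to the identity as we wish if $l_1$ is large. We write $\PP$ for the law of $\omega$ and also for the law of $h_\omega$. For large $l_1$ the following hold.
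\begin{enumerate}
\item[(R1)] The factors of level at least $l$ move any point by a total distance of at most $\rho_l/2$.
\item[(R2)] The factor of $c\in\mathcal C_l$ is the identity outside $B(c,5\rho_l)$, and it equals $\Psi_{a_l\omega_c}$ on $B(c,3\rho_l)$.
\end{enumerate}
Any subfamily of the factors composes to some $h_{\omega'}$, obtained by setting the other coordinates to zero.

\subsection{Partitions and averaging}

Decompose $\bE$ into finitely many bi-Lipschitz images of cubes, and subdivide dyadically. This gives partitions $\cp_l$, each refining the previous one. In a component of dimension $d'$, the cells of $\cp_l$ have diameter at most $Cs_l$ and measure at least $s_l^{d'}/C$. Let $\Pi_l$ and $Q_l=1-\Pi_l$ be the associated operators. We also view $Q_l$ as a signed kernel $Q_l(\bx,\cdot)$.

\begin{Lemma}\label{LemKernels}
There are $C_0>1$ and, for large $l$, probabilities $\pi_l$ on $\{|\theta|\le C_0\rho_l\}$ such that the kernel
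$$\cv_l(\bx,\cdot)=\int J\Psi_\theta(\bx)\,\delta_{\hat\Psi_\theta(\bx)}\,d\pi_l(\theta)$$
has the following properties.
\begin{enumerate}
\item $|Q_l(\bx,\cdot)|\le C_0\cv_l(\bx,\cdot)$.
\item Let $U=h_{\omega'}$ for some $\omega'\in\Omega$, let $\by\in\bE$, and let $\omega_c$ be distributed as a coordinate of $\Omega$. Then
$$\Big|\mathbb E\Big[J(U\circ\Psi_{a_l\omega_c})(\by)\;Q_l\big(\hat U\hat\Psi_{a_l\omega_c}\by,\cdot\big)\Big]\Big|\le2^{-l^3/2}\,JU(\by)\,\cv_l(\hat U\by,\cdot).$$
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\lambda_t$ be the uniform probability on $\{|\theta|\le t\}$. By the submersion property, for small $t$ the normalized volume on $B(\bx,t)$ is at most $C$ times the image of $\lambda_{Ct}$ under $\theta\mapsto\hat\Psi_\theta(\bx)$. Take $\pi_l=\frac13(\delta_0+\lambda_{Cs_l}+\lambda_{C\rho_l})$ with $C$ large. Since $J\Psi_\theta\ge1/2$ for small $\theta$, we get (1), and also
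\begin{equation}\label{EqBall}
\fm|_{B(\bx,\rho_l)}\le C\,\cv_l(\bx,\cdot).
\end{equation}

The maps $\theta\mapsto\hat U\hat\Psi_\theta\by$ form a compact family of submersions near $0$. Integrate along their fibers. This shows that the measure
$$\mathbb E\big[J(U\circ\Psi_{a_l\omega_c})(\by)\,\delta_{\hat U\hat\Psi_{a_l\omega_c}\by}\big]$$
has a density $\varrho$ which is supported in $B(\hat U\by,Ca_l)$ and has Lipschitz constant at most $Ca_l^{-q-1}$. The signed measure in (2) has density $\varrho-\Pi_l\varrho$. This is supported in $B(\hat U\by,\rho_l)$ and is bounded by $Ca_l^{-q-1}s_l$. Since $JU$ is bounded below, (2) follows from \eqref{EqBall} for large $l$.
\end{proof}

\section{Orbits with repetitions}\label{SecRepetitions}

Fix $f\in C^\infty(M,M)$ and write $g_\omega=h_\omega\circ f$. Let $\mathcal F$ be the compact set of maps $\Psi_\theta\circ g_\omega$ with $|\theta|\le1$, and let $\Lambda\ge2$ be a Lipschitz constant for it. We make the following choices, in this order.

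\begin{itemize}
\item Take numbers $P_*>\beta_*$, and put $\eps=(P_*-\beta_*)/100$.
\item Take $T_0$ such that $2C_0\le e^{\eps T_0}$ and Lemma~\ref{LemYomdin} applies to all $T\ge T_0$. Fix $T\ge T_0$.
\item Take $\omega_*\in\Omega$ and a continuous $\phi_*$ such that $g_*=g_{\omega_*}$ satisfies $P(g_*,\phi_*)<P_*$ and $\beta(g_*,\phi_*)<\beta_*$.
\item Take $\eta$ from Lemma~\ref{LemYomdin}, small enough that $\phi_*$ varies by at most $\eps$ between points at distance at most $\eta$.
\end{itemize}

For a large $N_0$, a maximal $(N_0,\eta/4)$-separated set $\mathcal S$ for $g_*$ satisfies
\begin{equation}\label{EqSpanning}
\sum_{x\in\mathcal S}e^{S_{N_0}\phi_*(x)}\le e^{N_0P_*},
\end{equation}
and $\max S_{N_0}\phi_*<N_0\beta_*$. By continuity there is $\delta_0>0$ such that every $\delta_0$-pseudo-orbit $x_0,\dots,x_{N_0-1}$ of $g_*$ stays within $\eta/2$ of the orbit of a point of $\mathcal S$, and satisfies
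\begin{equation}\label{EqBeta}
\sum_{i<N_0}\phi_*(x_i)\le N_0\beta_*.
\end{equation}
Finally, let $\Omega_*$ be an open neighborhood of $\omega_*$, defined by conditions on finitely many coordinates, on which $g_\omega$ is uniformly within $\delta_0/2$ of $g_*$. From now on, constants $C$ and the meaning of ``large $l$'' may depend on these choices, but not on $n$ or on $\omega\in\Omega_*$.

Let $g=g_\omega$ with $\omega\in\Omega_*$. Let $\theta=(\theta_1,\dots,\theta_{n-1})$ with $|\theta_j|\le C_0\rho_l$. Put $g_i=\Psi_{\theta_j}\circ g$ if $i=jT$ with $1\le j<n$, and $g_i=g$ for all other $i\ge1$. A point $\bx=(x,E)$ has the orbit $x_i=g_i\circ\dots\circ g_1(x)$ and the weight
$$W_\theta(\bx)=\exp\Big(\sum_{i<Tn}\phi_*(x_i)\Big)\,J(g_{Tn}\circ\dots\circ g_1)(\bx).$$

We consider two such orbits, given by $(\theta,\bx)$ and $(\theta',\bx')$, for the same $g$. An \emph{index} is a time together with a choice of one of the two orbits. Indices of the first orbit precede those of the second. The $2n-2$ indices with times $T,2T,\dots,(n-1)T$ are the \emph{junctions}. Given a constant $C_1$, a junction is \emph{crowded} if its point is within $C_1\rho_l$ of the point of another index with time at most $Tn$. Let $\mathcal R$ be the set of pairs $(\bx,\bx')$ with more than $\frac32n-2$ crowded junctions.

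\begin{Lemma}[Repetitions lose pressure]\label{LemRepetitions}
Fix $C_1$. For large $l$ and $1\le n\le l^6$,
\begin{align}
\iint_{\bE\times\bE}W_\theta(\bx)W_{\theta'}(\bx')\,d\fm\,d\fm&\le e^{Cl}e^{2Tn(P_*+3\eps)},\label{EqAll}\\
\iint_{\mathcal R}W_\theta(\bx)W_{\theta'}(\bx')\,d\fm\,d\fm&\le e^{Cl}e^{2Tn(P_*-34\eps)}.\label{EqCrowded}
\end{align}
\end{Lemma}

\begin{proof}
Let $t$ be the largest multiple of $N_0$ with $\Lambda^{3t}\le2^{l/2}$. For large $l$ it is comparable to $l$ and exceeds $T$. Both orbits are $C\rho_l$-pseudo-orbits of $g$ and $\delta_0$-pseudo-orbits of $g_*$. In particular, if $\rho\ge\rho_l$, then
\begin{equation}\label{EqFollow}
\dist(x_i,x_{i'})\le\rho\quad\Longrightarrow\quad\dist(x_{i+j},x_{i'+j})\le C\Lambda^j\rho\quad(j\ge0)
\end{equation}
for any indices $i,i'$. Cut each orbit into $m=\lfloor Tn/t\rfloor+1$ consecutive \emph{segments} of length $t$.

\emph{Step 1: many segments are copies.} Let $(\bx,\bx')\in\mathcal R$, and consider the indices with time at most $Tn+T$. By \eqref{EqFollow} there is $\rho=C\Lambda^T\rho_l$ such that at least $T(\frac32n-2)$ of them have their point within $\rho$ of the point of another one.

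Let $I$ be the set of indices with time at most $Tn-2t$. It omits at most $8t$ of the indices under consideration. Call $i\in I$ \emph{old} if $\dist(x_i,x_{i'})\le2\rho$ for some earlier $i'\in I$, and \emph{new} otherwise. The points of new indices are more than $2\rho$ apart. So an index within $\rho$ of a different new index is not new, and it is within $\rho$ of only one new index. If there are $K$ old indices, then at most $K+8t$ new indices have a neighbor within $\rho$. Hence $T(\frac32n-2)\le2(K+8t)$, and
$$K\ge\tfrac34Tn-9t.$$

If a segment contains an old index, then by \eqref{EqFollow} the next segment is a \emph{copy}. By this we mean that it stays within $C2^{-l/2}$ of a string of $t$ consecutive points which begins at an earlier index and ends by time $Tn$. So the copies have total length $L\ge\frac34Tn-9t$.

\emph{Step 2: coding.} A \emph{scheme} declares some segments to be copies and gives, for each of them, the index where its source begins. A \emph{code} is a scheme together with a point of $\mathcal S$ for each block of length $N_0$ in the other segments. There are at most $(2mt+1)^{2m}$ schemes. Since $n\le l^6$ and $t$ is comparable to $l$, this number is at most $e^{Cl}e^{\eps Tn}$.

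A code determines points $c_i$, by induction on the index. Outside the copies, use the $g_*$-orbits of the chosen points of $\mathcal S$. In a copy, repeat the points already assigned to its source. Every pair in $\mathcal R$ has a code with $L\ge\frac34Tn-9t$ such that $\dist(x_i,c_i)\le\eta/2$ outside the copies, and everywhere
$$\dist(x_i,c_i)\le\eta/2+2mt\cdot C2^{-l/2}\le\eta.$$
Every pair, in $\mathcal R$ or not, has such a code with $L=0$.

\emph{Step 3: summation.} By Lemma~\ref{LemYomdin}, the product of the two Jacobians has integral at most $Ce^{2\eps Tn}$ over the pairs with a given code. The sum of $\phi_*$ over the copies is at most $\beta_*L$, by \eqref{EqBeta}. On the other segments, $\phi_*(x_i)\le\phi_*(c_i)+\eps$. By \eqref{EqSpanning}, the codes with a given scheme therefore contribute at most
$$e^{Ct}\,e^{2\eps Tn}\,e^{(P_*+\eps)(2Tn-L)+\beta_*L}.$$
After summing over the schemes, we get at most $e^{Cl}\exp\big(2Tn(P_*+3\eps)-100\eps L_0\big)$, where $L_0$ is a lower bound for $L$. Take $L_0=0$ for \eqref{EqAll}, and $L_0=\frac34Tn-9t$ for \eqref{EqCrowded}.
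\end{proof}

\section{Constructing a finite model}\label{SecConstruction}

We keep the notation of Section~\ref{SecRepetitions}. We first prove \eqref{EqModel} for the partition $\cp_l$ and times $n\le l^6$, using only the perturbations of level $l$. We then combine the levels.

\subsection{One scale}

Let $g=g_\omega$. A \emph{path} is a sequence $\bx_0,\dots,\bx_{n-1}$ in $\bE$. Its \emph{positions} are $x_0,\dots,x_{Tn-1}$, where $x_{jT}$ is the base point of $\bx_j$ and $x_{jT+i}=g^i(x_{jT})$ for $0\le i<T$. For Borel sets $\Gamma,\Gamma'\subset\bE$ and a bounded Borel function $\Xi$ of the positions, define
\begin{equation}\label{EqX}
X(\omega)=\int\mathbf 1_\Gamma(\bx_0)\,\Xi\,\mathbf 1_{\Gamma'}(\hat g^T\bx_{n-1})\prod_{j=0}^{n-1}Jg^T(\bx_j)\prod_{j=1}^{n-1}Q_l(\hat g^T\bx_{j-1},d\bx_j)\,d\fm(\bx_0).
\end{equation}

\begin{Proposition}[Second moment]\label{PropMoment}
If $l$ is large, $n\le l^6$ and $|\Xi|\le\exp\sum_{i<Tn}\phi_*(x_i)$, then
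$$\int_{\Omega_*}|X|^2\,d\PP\le e^{Cl}e^{2Tn(P_*-33\eps)}.$$
\end{Proposition}

\begin{proof}
Take $l$ larger than the levels that define $\Omega_*$, and fix the coordinates of all levels less than $l$. Let $f_l$ be $f$ followed by the factors of those levels. Write $\rho=\rho_l$.

\emph{Step 1: patterns.} The quantity $|X|^2=X\overline X$ is an integral over pairs of paths. The \emph{entry points} of a path are $y_i=f_l(x_{i-1})$, for $1\le i\le Tn$. These are the points on which the factors of level $l$ begin to act. A junction of a pair of paths is \emph{private} if its entry point is at distance more than $10\rho$ from all the other $2Tn-1$ entry points. Its \emph{center} is the first $c\in\mathcal C_l$ within $\rho$ of its entry point. The \emph{pattern} of the pair is the set of private junctions, together with their centers. Split the integral according to the pattern:
$$|X|^2=\sum_\varpi X_\varpi.$$

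Fix a pattern $\varpi$ that can occur, with $k$ private junctions. Their centers $c_1,\dots,c_k$ are distinct. Fix all coordinates of $\omega$ other than $\omega_{c_1},\dots,\omega_{c_k}$. Let $g_0$ be the map obtained by setting these $k$ coordinates to zero.

In a pair with pattern $\varpi$, each entry point is at distance more than $9\rho$ from $c_i$, except the one whose center is $c_i$. By (R1) and (R2), the factor of $c_i$ has no effect near the corresponding positions. Private junctions occur only at the ends of blocks of $T$ steps, and the next block starts at a new variable $\bx_j$. So we can argue by induction along each block, and we obtain the following facts.
\begin{enumerate}
\item[(a)] A pair of paths has pattern $\varpi$ for $g$ if and only if it has pattern $\varpi$ for $g_0$. In that case its positions for the two maps coincide.
\item[(b)] For such a pair, $g=g_0$ near each position, except at the step leading to a private junction.
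\item[(c)] Near the position preceding the private junction with center $c$, we have $g=U\circ\Psi_{a_l\omega_c}\circ V$ and $g_0=U\circ V$. Here $V$ is $f_l$ followed by the factors of $g_0$ that precede $c$ in level $l$, and $U$ is the composition of the factors of $g_0$ that follow $c$.
\end{enumerate}

\emph{Step 2: averaging.} By (a) and (b), on the set of pairs with pattern $\varpi$, neither that set nor the functions $\Xi$, $\mathbf 1_\Gamma$, $\mathbf 1_{\Gamma'}$ in \eqref{EqX} depend on $\omega_{c_1},\dots,\omega_{c_k}$. The same is true of the Jacobian of the last block, and of the kernels
$$Jg^T(\bx_{j-1})\,Q_l(\hat g^T\bx_{j-1},d\bx_j)$$
at the junctions that are not private. By (c), the kernel at the private junction with center $c_i$ depends only on $\omega_{c_i}$.

These coordinates are independent. So averaging $X_\varpi$ over them replaces each private kernel by its own average. By Lemma~\ref{LemKernels}(2), the absolute value of that average is at most
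$$2^{-l^3/2}\,Jg_0^T(\bx_{j-1})\,\cv_l(\hat g_0^T\bx_{j-1},d\bx_j).$$
By Lemma~\ref{LemKernels}(1), the other kernels obey the same bound with $C_0$ in place of $2^{-l^3/2}$.

We now take absolute values and insert the definition of $\cv_l$. The paths become the orbits of Section~\ref{SecRepetitions} for the map $g_0$, whose parameter lies in $\Omega_*$. Therefore
$$|\mathbb E X_\varpi|\le C_0^{2n}\,2^{-kl^3/2}\sup_{\theta,\theta'}\iint_{\{\text{pattern }\varpi\}}W_\theta(\bx)W_{\theta'}(\bx')\,d\fm\,d\fm.$$

\emph{Step 3: summation.} Along these orbits $\dist(x_i,y_i)\le C\rho$. So, for a suitable $C_1$, every junction that is not private is crowded. If $k<n/2$, the domain of integration thus lies in $\mathcal R$, and we use \eqref{EqCrowded}. If $k\ge n/2$, we use \eqref{EqAll}.

There are at most $\binom{2n}k(C2^{dl})^k$ patterns with $k$ private junctions, and $C2^{dl}2^{-l^3/2}\le2^{-l^3/3}$ for large $l$. Summing, we bound the average of $|X|^2$ by
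$$(2C_0)^{2n}e^{Cl}\Big(e^{2Tn(P_*-34\eps)}+2^{-nl^3/6}e^{2Tn(P_*+3\eps)}\Big).$$
For large $l$ the second term is smaller than the first. Finally, $2C_0\le e^{\eps T}$.
\end{proof}

Next we let the potential vary. Let $(\mathsf e_m)_{m\ge1}$ be an orthogonal basis of real eigenfunctions of the Laplacian on $M$, ordered by eigenvalue and scaled to have supremum norm $1$. Put $w_m=\eps/(2m^2)$, so that $\sum w_m\le\eps$, and
$$\cq=\Big\{\sum_mb_m\mathsf e_m\,;\ b_m\in\CC,\ |b_m|\le w_m\Big\}.$$
By Weyl's law and the Sobolev embedding, $\frac12\cq$ contains a neighborhood of $0$ in $C^r(M,\CC)$, for some $r$ that depends only on $d$.

Given $\psi_0,\psi_1,\ldots\in\cq$, define operators $\ck_1,\ck_2,\dots$ by
$$\ck_ju=\exp\Big(\sum_{i<T}(\phi_*+\psi_{(j-1)T+i})\circ g^i\Big)\,Jg^T\cdot u\circ\hat g^T.$$
Taking suprema over all such sequences, put
\begin{align*}
A_l(n)&=\sup\big\|\Pi_l\,\ck_1Q_l\ck_2\cdots Q_l\ck_n\,\Pi_l\big\|,\\
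B_l(n)&=\sup\big\|\Pi_{l+1}\ck_1Q_l\ck_2\cdots Q_l\ck_n\Pi_{l+1}\big\|.
\end{align*}
The partitions are nested, so $A_l(n)\le B_l(n)$. Let $\kappa_*=e^{T(P_*-32\eps)}$.

\begin{Corollary}\label{CorOneScale}
For almost every $\omega\in\Omega_*$ and every sufficiently large $l$, depending on $\omega$,
\begin{equation}\label{EqOneScale}
B_l(n)\le e^{l^4}\kappa_*^n\qquad\text{for }1\le n\le l^6.
\end{equation}
\end{Corollary}

\begin{proof}
For cells $\Gamma,\Gamma'\in\cp_{l+1}$, the number $\int_\Gamma\ck_1Q_l\cdots Q_l\ck_n\mathbf 1_{\Gamma'}\,d\fm$ is the integral \eqref{EqX} with $\Xi=\exp\sum_i(\phi_*+\psi_i)(x_i)$. Write $\psi_i=\sum_mb_{im}\mathsf e_m$ and expand in the variables $b_{im}$. This gives $X=\sum_\alpha b^\alpha X_\alpha/\alpha!$, summed over finitely supported multi-indices. Here $X_\alpha$ corresponds to
$$\Xi_\alpha=\exp\Big(\sum_i\phi_*(x_i)\Big)\prod_{i,m}\mathsf e_m(x_i)^{\alpha_{im}}.$$
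Proposition~\ref{PropMoment} applies to every $X_\alpha$. Moreover $\sum_\alpha\prod_{i,m}w_m^{\alpha_{im}}/\alpha!\le e^{\eps Tn}$. Hence the supremum of $|X|$ over all sequences $(\psi_i)$ is bounded by a function whose integral over $\Omega_*$ is at most $e^{Cl}\kappa_*^n$.

There are at most $e^{Cl^3}$ cells, each of measure at least $e^{-Cl^3}$. So $B_l(n)$ is bounded by a function with integral at most $e^{Cl^3}\kappa_*^n$. By Markov's inequality, \eqref{EqOneScale} fails with probability at most $l^6e^{Cl^3-l^4}$. Now apply the Borel--Cantelli lemma.
\end{proof}

\subsection{All times}

\begin{Lemma}\label{LemAllTimes}
There is an absolute constant $C_2$ with the following property. If $l_0\ge2$ and \eqref{EqOneScale} holds for all $l\ge l_0$, then
$$A_l(n)\le e^{l^4}\kappa_*^n\,e^{\gamma_ln}\qquad\text{for all }l\ge l_0\text{ and }n\ge1,$$
where $\gamma_l=C_2\sum_{j\ge l}j^{-2}$.
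\end{Lemma}

\begin{proof}
Fix $n_*$. We prove the inequality for $n\le n_*$ by downward induction on $l$. Put $N=l^6$. For $n\le N$ the inequality follows from \eqref{EqOneScale}, and this starts the induction. So let $N<n\le n_*$, and assume the inequality at level $l+1$.

Write $Q_l=Q_{l+1}+R$, where $R=\Pi_{l+1}-\Pi_l$. This is an orthogonal projection, and $R=\Pi_{l+1}R\Pi_{l+1}$. Expand the product $\Pi_l\ck_1Q_l\cdots Q_l\ck_n\Pi_l$. Its terms are labeled by the sets $V$ with $\{0,n\}\subset V\subset\{0,\dots,n\}$, where $0<i<n$ belongs to $V$ if $R$ is chosen between $\ck_i$ and $\ck_{i+1}$. Given $V$, \emph{mark} the points $t_0=0$ and
$$t_j'=\max\big(V\cap[t_j,t_j+N]\big),\qquad t_{j+1}=\min\big(V\cap(t_j+N,n]\big),$$
stopping as soon as $n$ is marked.

The sets $V$ with given marked points are exactly those that contain them, are arbitrary in each $(t_j,t_j')$, and miss each $(t_j',t_{j+1})$. Sum over these sets. The result is a product of pieces of two kinds, joined by copies of $R$. The piece from $t_j$ to $t'_j$, if it is not empty, has $Q_l$ between its factors and length at most $N$. Its norm is at most $B_l(t_j'-t_j)$. The piece from $t'_j$ to $t_{j+1}$ has $Q_{l+1}$ between its factors. Its norm is at most $A_{l+1}(t_{j+1}-t'_j)$.

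There are at most $n/N+1\le2n/N$ pieces of each kind. So at most $4n/N$ points of $[1,n]$ are marked, and they can be chosen in at most $N^{4n/N}$ ways. The marked set determines the sequence $(t_j,t_j')$. Therefore
$$A_l(n)\le\kappa_*^n\,e^{\gamma_{l+1}n}\big(e^{l^4}e^{(l+1)^4}N^2\big)^{2n/N}\le\kappa_*^n\,e^{(\gamma_{l+1}+C_2l^{-2})n}.\qedhere$$
\end{proof}

\begin{maintheorem}[Existence of finite models]\label{ThmD}
Fix a continuous $\phi_0$. For almost every $C^\infty$ map $g$ and every hyperbolic $\phi\in\phi_0+C^\infty(M)$, the pair $(g^T,\sum_{i<T}\phi\circ g^i)$ has a finite model for every sufficiently large $T$.
\end{maintheorem}

\begin{proof}[{\bf Proof of Theorem~\ref{ThmD}}]
Fix $f$, rational numbers $P_*>\beta_*$, and $T\ge T_0$. Note that $T_0$ depends only on $f$, $P_*$ and $\beta_*$. Let $\mathcal A$ be the set of pairs $(\omega,\phi)\in\Omega\times(\phi_0+C^\infty(M))$ such that
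$$P_*-\eps<P(g_\omega,\phi)<P_*\qquad\text{and}\qquad\beta(g_\omega,\phi)<\beta_*.$$
Take $(\omega_*,\phi_*)\in\mathcal A$. By Corollary~\ref{CorOneScale} and Lemma~\ref{LemAllTimes}, for almost every $\omega\in\Omega_*$ there is a level $l$ such that
\begin{equation}\label{EqFinal}
A_l(n)\le e^{l^4}e^{Tn(P_*-31\eps)}\qquad\text{for all }n\ge1.
\end{equation}
Suppose in addition that $(\omega,\phi)\in\mathcal A$ and $\phi-\phi_*\in\frac12\cq$. Then \eqref{EqFinal} covers the potential $\phi$, with an arbitrary element of $\frac12\cq$ added at the start of each block of $T$ steps. Also $T(P_*-31\eps)<TP(g_\omega,\phi)$, and the right side is the pressure of $(g_\omega^T,\sum_{i<T}\phi\circ g_\omega^i)$. So $\cp_l$ is a finite model for this pair.

The set $\Omega_*\times(\phi_*+\frac12\cq)$ contains a neighborhood of $(\omega_*,\phi_*)$ in the separable metrizable space $\Omega\times(\phi_0+C^\infty(M))$. Hence countably many of these sets cover $\mathcal A$. Discard the corresponding null sets of $\omega$, for all of the countably many triples $(P_*,\beta_*,T)$. Every pair $(\omega,\phi)$ with $\phi$ hyperbolic for $g_\omega$ belongs to $\mathcal A$ for some rational $P_*>\beta_*$. This proves the theorem.
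\end{proof}

\begin{proof}[{\bf Proof of Theorems~\ref{ThmA} and~\ref{ThmB}}]
Take $g$, $\phi$ and $T$ as in Theorem~\ref{ThmD}. Equilibrium states of $(g,\phi)$ are equilibrium states of $(g^T,\sum_{i<T}\phi\circ g^i)$. By Theorem~\ref{ThmFinite}, the latter span a finite dimensional space. Distinct ergodic measures are linearly independent, so $(g,\phi)$ has finitely many ergodic equilibrium states.

Let $\mu$ be one of them. It has finitely many ergodic components for $g^T$, and they are equilibrium states. By Theorem~\ref{ThmMixing}, the eigenvalues of each component form a finite group. So there is a multiple $T'$ of $T$ such that the ergodic components of $\mu$ for $g^{T'}$ have no eigenvalue other than $1$. Theorem~\ref{ThmD} applies to $T'$ as well. By Theorem~\ref{ThmMixing}, these components are exponentially mixing for $g^{T'}$.

The map $g$ permutes them cyclically. If $p$ is their number, each is invariant under $g^p$. Replacing $v$ by $v\circ g^{pi}$, $0\le i<T'/p$, shows that each is exponentially mixing for $g^p$. This proves Theorem~\ref{ThmB}. Theorem~\ref{ThmA} is the case $\phi=0$.
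\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{ThmC}}]
Apply Lemma~\ref{LemDeterminant}(3) to $g^T$, in the two directions $\pm\sum_{i<T}\xi\circ g^i$.
\end{proof}

\section{Examples and applications}\label{SecExamples}

\begin{Example}[Whole homotopy classes]
Suppose that the action of $f$ on real homology has spectral radius greater than $1$. By Yomdin's theorem \cite{Yo}, every smooth map homotopic to $f$ has positive entropy. So almost every map in this homotopy class has finitely many ergodic measures of maximal entropy, each exponentially mixing up to a period. This covers all maps of degree at least $2$ of any sphere. It also covers all maps of a torus whose linear part has an eigenvalue outside the closed unit disc.
\end{Example}

\begin{Example}[Exceptional maps]
Let $A$ be a linear Anosov map of a torus and $R$ a rotation of the circle. If $R$ is the identity, $A\times R$ has uncountably many ergodic measures of maximal entropy. If $R$ is irrational, there is only one, and it is not mixing up to any period. So neither conclusion of Theorem~\ref{ThmA} holds for every map.
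\end{Example}

\begin{Example}[Expanding measures]
If $\max\phi-\min\phi<\htop(g)$, then
$$P(g,\phi)\ge\htop(g)+\min\phi>\max\phi\ge\beta(g,\phi),$$
so $\phi$ is hyperbolic. For a typical $g$, Theorem~\ref{ThmB} thus applies to all smooth potentials with oscillation less than the entropy. When an ergodic equilibrium state of such a potential is an expanding measure, we obtain exponential decay of its correlations up to a period. The tail estimate for expansion and critical recurrence assumed in \cite{Pi} is not needed, nor is any condition on the critical set.
\end{Example}

The finite model also turns the subexponential error in Kozlovski's formula into a polynomial upper bound.

\begin{Corollary}
For almost every $C^\infty$ map $g$ with $\htop(g)>0$ there are $C,N$ such that
$$\int_M\|\wedge^kDg^n(x)\|\,dx\le Cn^Ne^{n\htop(g)}\qquad(0\le k\le d,\ n\ge1).$$
\end{Corollary}

\begin{proof}
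By Theorem~\ref{ThmD} and Lemma~\ref{LemDeterminant}, the series $\sum_nz^n\int Jg^{Tn}\,d\fm$ is meromorphic on a disc larger than its disc of convergence, whose radius is $e^{-T\htop(g)}$. So its coefficients are $O(n^Ne^{Tn\htop(g)})$. Now use $Jg^{n+1}\le C\,Jg^n$ and \eqref{EqWedge} below.
\end{proof}

\subsubsection*{Further questions}
Our construction uses perturbations at all scales, so it does not show that the conclusions hold on an open set of maps. It does not decide whether the equilibrium states have nonzero Lyapunov exponents. We also do not know whether a single null set of maps serves for all H\"older potentials.

\section{Appendix}

We prove Proposition~\ref{PropKozlovski}. The lower bound follows the arguments of Przytycki \cite{Pr} and Newhouse \cite{N1}. All norms on linear maps between $k$-th exterior powers are equivalent, so
\begin{equation}\label{EqWedge}
C^{-1}\|\wedge^kDF^n(x)\|\le\int JF^n(x,E)\,dE\le C\|\wedge^kDF^n(x)\|,
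\end{equation}
where the integral is over the $k$-planes at $x$.

\begin{proof}[{\bf Proof of Proposition~\ref{PropKozlovski}}]
For the upper bound, cover $M$ by the dynamical balls of a maximal $(Tn+1,\eta)$-separated set, and apply Lemma~\ref{LemYomdin} to each ball. Since $\eps$ and $\eta$ are arbitrarily small and $Z_{n+1}\le CZ_n$, we get $\limsup\frac1n\log Z_n\le P(F,\Phi)$.

For the lower bound, fix an ergodic $\mu$ and $\eps>0$. The Oseledets theorem for cocycles that need not be invertible \cite{FLQ} applies on the natural extension. It gives a measurable splitting $E^u\oplus E^{cs}$ with $DF\,E^u=E^u$ and $DF\,E^{cs}\subset E^{cs}$. The exponents are positive on $E^u$ and lie in $[-\infty,0]$ on $E^{cs}$. Let $\pi^u,\pi^{cs}$ be the projections, and let $k=\dim E^u$. For large $K$, there is a set $G$ of measure greater than $0.9$ on which, for all $j\ge0$,
$$\|\pi^u\|,\|\pi^{cs}\|\le K,\qquad\|(DF^j|_{E^u})^{-1}\|\le K,\qquad\|DF^j|_{E^{cs}}\|\le Ke^{\eps j}.$$
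By Birkhoff's theorem, for large $n$ there is $G_n\subset G$ of measure greater than $1/2$ with two properties. Its orbits visit $G$ in every subinterval of $[0,2n]$ of length $\eps n$, and they satisfy $S_n\Phi\ge n(\int\Phi\,d\mu-\eps)$.

Take an orbit $(x_j)$ starting in $G_n$, and use subscripts for objects at time $j$. For $0\le i\le j\le n$,
\begin{equation}\label{EqGreen}
\|(DF^{j-i}|_{E^u_i})^{-1}\pi^u_j\|\le e^{c\eps n},\qquad\|DF^{j-i}\pi^{cs}_i\|\le e^{c\eps n},
\end{equation}
where $c$ depends only on $F$. To see the first inequality, take visits $i'\le i$ and $j'\ge j$ within $\eps n$ of $i$ and $j$. The operator equals $DF^{i-i'}(DF^{j'-i'}|_{E^u_{i'}})^{-1}\pi^u_{j'}DF^{j'-j}$. The case $i=j$ bounds all the projections, and this gives the second inequality when $j-i\le\eps n$. Otherwise, factor through the first visit after time $i$.

In exponential charts along the orbit, $F$ has the form $v\mapsto DF(x_j)v+R_j(v)$, with $R_j(0)=0$ and $\|DR_j(v)\|\le C|v|$. Let $\delta=e^{-4c\eps n}$. Take $p\in E_0^{cs}$ and $p'\in E_n^u$ of norm at most $\delta$, and consider the equations
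$$v_j=DF^jp+(DF^{n-j}|_{E^u_j})^{-1}p'+\sum_{i<j}DF^{j-i-1}\pi^{cs}_{i+1}R_i(v_i)-\sum_{j\le i<n}(DF^{i+1-j}|_{E^u_j})^{-1}\pi^u_{i+1}R_i(v_i).$$
By \eqref{EqGreen}, for large $n$ the right side is a contraction of the set $\{\max_j|v_j|\le3e^{c\eps n}\delta\}$. Its fixed point is an orbit of $F$ with $\pi_0^{cs}v_0=p$ and $\pi^u_nv_n=p'$. For any fixed $\eta>0$ and large $n$, this orbit starts in the dynamical ball $B_n(x_0,\eta)$.

So, for each $p$, the image of $(p+E^u_0)\cap B_n(x_0,\eta)$ under $\pi_n^u\circ F^n$ contains the $\delta$-ball of $E_n^u$. Apply the area formula and integrate over $p$. We get
$$\int_{B_n(x_0,\eta)}\|\wedge^kDF^n\|\,dx\ge e^{-c'\eps n},$$
where $c'$ depends only on $F$.

By the Brin--Katok formula \cite{BK}, if $\eta$ is small and $n$ is large, the projection of $G_n$ to $M$ contains at least $e^{n(h_\mu(F)-\eps)}$ points whose balls $B_n(\cdot,\eta)$ are disjoint. We may also assume that $\Phi$ varies by at most $\eps$ on $\eta$-balls. Summing over these points and using \eqref{EqWedge},
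$$\liminf_n\frac1n\log Z_n\ge h_\mu(F)+\int\Phi\,d\mu-(c'+3)\eps.$$
Let $\eps\to0$, and take the supremum over ergodic $\mu$.
\end{proof}

\end{document}
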